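\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib,parskip}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\CLS}{\mathsf{CLS}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\eps}{\epsilon}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Correlated Equilibria of Congestion Games Are CLS-Complete\\ under Quasi-Polynomial Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A correlated equilibrium of a congestion game can be computed in polynomial time when the strategies are listed explicitly. For games with exponentially many strategies, such as routes in a network, the complexity question goes back to \citet{PR08}. Recent $\PPAD$-hardness results for general-sum games do not cover congestion games, whose equilibria lie in the subclass $\CLS=\PPAD\cap\PLS$. We show that computing a correlated equilibrium of a network congestion game with linear latencies is $\CLS$-complete under quasi-polynomial-time reductions, for every sufficiently large polynomial bound on the support. The same holds for normal-form correlated equilibria of two-player extensive-form games in which both players have the same payoff. Up to such reductions, correlated equilibria in these games are exactly as hard as mixed Nash equilibria.
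\end{abstract}

\section{Introduction}

The {\em correlated equilibrium} (CE) of \citet{Aumann74} owes much of its standing in computer science to two algorithms. Players who minimize swap regret converge to a CE, and the ellipsoid method finds one in most succinctly described games \citep{PR08,JLB15}. In their classical forms, both take time polynomial in the number of pure strategies. That number is exponential when a strategy is a plan in a game tree or a route in a network.

\citet{DFGSZ24} proved that swap regret cannot be minimized at a polynomial rate in extensive-form games. They asked whether computing a CE by any method is hard. The same authors, with Anagnostides, later named three classes in which this question matters: concave games, extensive-form games, and congestion or routing games \citep{ADF26a}. Table~\ref{tab} shows the progress in the literature.

\begin{table}[htp]
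\centering\small
\begin{tabular}{@{}llll@{}}
\bf Games & \bf Support allowed & \bf Complexity of a CE & \\
\toprule
Congestion, strategies listed & polynomial & polynomial time & \citep{PR08}\\
General-sum, concave or polytope & any polynomial & $\PPAD$-hard & \citep{ADF26b}\\
General-sum, extensive-form & quadratic & $\PPAD$-complete & \citep{CHPS26}\\
\midrule
Network congestion & any polynomial & $\CLS$-complete$^\dagger$ & this paper\\
Common-payoff, extensive-form & any polynomial & $\CLS$-complete$^\dagger$ & this paper\\
\bottomrule
\end{tabular}
\caption{The complexity of finding one correlated equilibrium. $^\dagger$Under quasi-polynomial-time reductions.}\label{tab}
\end{table}

The earlier reductions in the table exploit the players' conflicting interests to simulate an arbitrary Brouwer map. In a congestion game, all incentives come from a single potential \citep{Rosenthal73}. A mixed Nash equilibrium is a stationary point of that potential, so finding one lies in $\CLS$, the class that captures gradient descent \citep{DP11,FGHS23}. The question is whether correlation makes the problem any easier. We show that it essentially does not.

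\begin{theorem}[Main theorem, informal]
Computing a correlated equilibrium of a network congestion game with linear latencies is in $\CLS$, and every problem in $\CLS$ reduces to it in quasi-polynomial time. The same is true of two-player extensive-form games with common payoffs.
\end{theorem}

In particular, neither problem has a polynomial-time algorithm unless all of $\CLS$ can be solved in quasi-polynomial time. The theorem concerns equilibria that are written out, as a list of profiles or as a mixture of product distributions. It holds for exact equilibria and for accuracy given in binary. High accuracy is unavoidable here: best-response dynamics quickly reach any accuracy that is an inverse-polynomial fraction of the largest cost.

\section{Preliminaries}

\paragraph{Correlated equilibria.}
Let $\xi=(\xi^p)_p$ denote a pure strategy profile of a finite game with utilities $u_p$. A distribution $\mu$ over profiles is an {\em $\eps$-CE} if
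\[
\E_{\xi\sim\mu}\big[u_p(\psi(\xi^p),\xi^{-p})-u_p(\xi)\big]\le\eps
\]
for every player $p$ and every map $\psi$ from that player's pure strategies to themselves. By averaging, the inequality also holds for randomized $\psi$. For a constant $C$, the problem $\CE_C$ takes a game and a rational $\eps>0$, of total binary length $N$. It asks for an $\eps$-CE given as a list of at most $N^C$ profiles with their probabilities. Any polynomial-time algorithm that lists an $\eps$-CE solves $\CE_C$ for some $C$.

\paragraph{Network congestion games.}
We are given a directed graph, a source and a sink for each player, and an integer {\em slope} $c_e\ge0$ for each arc. Every player chooses a simple path from its source to its sink. If $\ell$ players use arc $e$, each of them pays $c_e\ell$ for it. A player's utility is minus its total payment. Players are unweighted, and every arc is available to everyone.

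\paragraph{Tree-form decision problems and extensive-form games.}
We use the model of \citet{DFGSZ24}. A tree-form decision problem is a rooted tree. The player selects a child at a {\em decision point}, and the environment selects one at an {\em observation point}. A pure strategy is identified with the indicator vector of the terminal nodes that it allows. A two-player {\em common-payoff extensive-form game} consists of two such problems and one bilinear utility, shared by the players. Its CEs are the {\em normal-form} correlated equilibria.

\paragraph{Total search problems.}
The class $\PLS$ has the following complete problem: given circuits $S:\{0,1\}^m\to\{0,1\}^m$ and $V:\{0,1\}^m\to\{0,\dots,2^d-1\}$, find $v$ with $V(S(v))\le V(v)$. The facts we need about $\PPAD$ and $\CLS$ are stated in the next section.

\section{Previous Results on Equilibrium Computation}

\subsection{Correlated equilibria with many strategies}

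For constant $\eps$ and normalized payoffs, the swap regret algorithms of \citet{DDFG24} and \citet{PR24a} compute an $\eps$-CE in polynomial time in both of our classes. If only linear deviations are allowed, even exact equilibria are tractable \citep{FP24}.

The closest lower bound to ours is due to \citet{ADF26b}. They prove that $\CE_C$ is $\PPAD$-hard, for every $C$, in general-sum concave and polytope games. We borrow their idea of running copies of a hard instance at several speeds and accounting for the entropy of the equilibrium. As they observe, discretizing their game is problematic, because the required grid grows with the support bound. They avoid this by using polytopes that encode a parabola to high precision. We have only paths and trees, and our payoffs must come from a potential. For extensive-form games, the hardness result of \citet{CHPS26} is for general-sum payoffs and specific quadratic support bounds.

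\subsection{Potential games}

Mixed Nash equilibria of congestion games are $\CLS$-complete \citep{BR21}; see \citet{APY26} for the network setting. Such results do not by themselves say anything about CEs, which are easy in the explicit games of \citet{BR21}. Our proof uses only the following two theorems.

\begin{theorem}[\citealp{FGHS23}]\label{th:cls}
$\CLS=\PPAD\cap\PLS$. This class contains the following problem: given a quadratic $f$, a polytope described by linear inequalities, and $\eta>0$ in binary, find a point $x$ of the polytope with $\langle\nabla f(x),w-x\rangle\le\eta$ for all its points $w$.
\end{theorem}

\begin{theorem}[\citealp{Rubinstein18}]\label{th:ppad}
For some constant $\gamma>0$, the following is $\PPAD$-hard. Given an affine map $G:[0,1]^r\to[-1,1]^r$, find $x\in[0,1]^r$ with $G_u(x)(w-x_u)\le\gamma$ for all $u\in[r]$ and $w\in\{0,1\}$.
\end{theorem}

Theorem~\ref{th:ppad} restates the hardness of approximate Nash equilibria in two-action polymatrix games, with $G_u$ the scaled payoff difference of player $u$. We say that such an $x$ {\em solves} $G$. The upper bound in our result follows from Theorem~\ref{th:cls} by standard arguments.

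\begin{corollary}[Upper bound]\label{cor:ub}
For $C\ge5$, the problem $\CE_C$ is in $\CLS$ for both of our classes of games.
\end{corollary}
\begin{proof}
For an extensive-form game, apply Theorem~\ref{th:cls} to the common utility. For a network game, apply it to $-\sum_ec_e(\sum_pf^p_e+\sum_{p<q}f^p_ef^q_e)$, where $f^p$ ranges over the unit flows of player $p$ with entries in $[0,1]$. Decompose each flow into paths and cycles. The cycles of one flow have total slope-weighted mass at most $\eta$, so discarding all cycles changes any expected cost by at most $O(N\eta)$. In both cases, a small enough $\eta$ gives an $\eps$-Nash equilibrium in which each player uses at most $N$ pure strategies.

Deviation gains depend only on the joint distributions of pairs of players, which are described by at most $N^4$ numbers. Maintain a mixture of product distributions with these pairwise marginals. Expand one player's mixed strategy into pure strategies, prune the mixture to $N^4+1$ components by Carath\'eodory's theorem, and continue with the next player \citep[cf.][]{KM94}. The result is the required list.
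\end{proof}

The same pruning turns any mixture of explicitly listed product distributions into a list of polynomial length. Our lower bound therefore covers that output format too.

\section{Main Result}

\begin{theorem}[Main theorem]\label{th:main}
For every problem in $\CLS$ there is a polynomial $n=n(s)$ with the following property. Given an instance of size $s$ and an integer $1\le k\le n$, one can construct in time $n^{O(k\log n)}$ a network congestion game and a rational $\eps>0$. From any $\eps$-CE supported on at most $2^{k^2/4}$ profiles, a solution of the instance can be recovered in time polynomial in the sizes of the game and the list. The same holds for two-player common-payoff extensive-form games.
\end{theorem}

\begin{corollary}\label{cor:main}
For both classes and every $C\ge5$, the problem $\CE_C$ is $\CLS$-complete under quasi-polynomial-time reductions. If some problem in $\CLS$ requires time $2^{s^{\Omega(1)}}$, then no algorithm lists an $\eps$-CE in time $N^{o(\log N/(\log\log N)^4)}$.
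\end{corollary}
\begin{proof}
For $k=\lceil\log^3n\rceil$ we have $N^C\le2^{O(\log^5n)}\le2^{k^2/4}$ once $n$ is large. For the second claim, take $k=\lceil n^c\rceil$ for a small constant $c>0$. The stated running time, and hence the support, is then $2^{o(k^2)}$.
\end{proof}

The proof of Theorem~\ref{th:main} has three steps. First, we show that stationary points are $\CLS$-hard to find even when each variable tolerates an inverse-polynomial error relative to its own weight. Second, we build a common-payoff game from many copies of that problem. Unless a CE displays a solution, it is spread out on each copy. The copies run at $k$ different speeds and are nested $k$ deep at each speed. The two devices multiply to force entropy $\Omega(k^2)$, while the logarithm of the game size grows only linearly in $k$. Third, we realize the game by trees and by a network.

\subsection{Stationary points at relative accuracy}

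\begin{theorem}\label{th:robust}
Every problem in $\CLS$ reduces in polynomial time to the following one. The input consists of integers $1\le W_1,\dots,W_n\le2^n$ and a function $\Phi=\phi_1+\dots+\phi_n$ on $[0,1]^n$, of bit length polynomial in $n$. Each $\phi_e$ is a monomial of degree at most four or a continuously differentiable piecewise quadratic function of one coordinate. Moreover, $|\phi_e|\le2^n$, and $\partial_u\phi_e$ is bounded by $W_u$ and $W_u$-Lipschitz in the maximum norm. Writing $g_u=\partial_u\Phi/W_u$, the task is to find a {\em stationary point}: an $x\in[0,1]^n$ with
\[
g_u(x)(w-x_u)\le1/n\qquad\text{for all }u\in[n],\ w\in\{0,1\}.
\]
\end{theorem}

By Theorem~\ref{th:cls}, we may assume that we hold an instance $(S,V)$ of the $\PLS$ problem and an instance $G$ of Theorem~\ref{th:ppad}, and that solving either one suffices. In this subsection, $O^*(\cdot)$ hides factors that are polynomial in the size of these instances and independent of $M$. The integer $M$ is a sufficiently large polynomial in that size. The {\em force} on a variable is the partial derivative with respect to it.

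The function $\Phi$ will perform a binary search on the value $V$. For this, variables of small weight must pass certificates to variables of large weight, which they do through {\em latches}. A latch can fail by resting at an unstable equilibrium. However, a failed latch behaves like a minimizing variable, and if many fail together they solve a min-max problem that encodes $G$.

\paragraph{A min-max problem.}
The following gadget adapts the device of \citet{BC26}, who use copies with different offsets to absorb an unknown force. Let $Q=\lceil196r/\gamma^2\rceil$. For $v\in[r]$ and $i\in\{0,\dots,QM^2\}$, introduce vectors $x^{vi},y^{vi}\in[0,1]^r$. Also introduce $t,a\in[0,1]^r$. Put $d^{vi}=y^{vi}-x^{vi}$ and $\theta_{vi}=i/Q-M^2a_v$, and define
\[
\Psi=\sum_{v}\Big[\sum_i\Big(t_v\langle G(x^{vi}),d^{vi}\rangle-\theta_{vi}\|d^{vi}\|_2^2\Big)-3rM^2a_v+Mt_vG_v(a)\Big].
\]

\begin{lemma}\label{lem:minmax}
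Suppose that, for all $w\in[0,1]$, we have $\partial_\nu\Psi\cdot(w-\nu)\le M^{-3}$ for each coordinate $\nu$ of $y,t,a$, and $\partial_\nu\Psi\cdot(w-\nu)\ge-M^{-3}$ for each coordinate $\nu$ of $x$. Then $a$ or one of the $x^{vi}$ solves $G$.
\end{lemma}
\begin{proof}
Assume that no $x^{vi}$ solves $G$. Fix $v,i$ and omit them from the notation. Let $J$ be the Jacobian of $G$. The forces on $y_u$ and $x_u$ are $tG_u-2\theta d_u$ and $t(J^\top d)_u-tG_u+2\theta d_u$. Use the hypothesis for $y_u$ with $w=x_u$ if $\theta>0$, and for $x_u$ with $w=y_u$ if $\theta<0$. In both cases $|\theta|d_u^2\le O^*(t)|d_u|+M^{-3}$, so
\[
|d_u|\le O^*(t/|\theta|)+(M^3|\theta|)^{-1/2}.
\]
For fixed $v$, the $\theta_{vi}$ form a progression with step $1/Q$, and at most two have $|\theta_{vi}|<1/Q$. Summing,
\begin{equation}\label{eq:dsum}
\sum_i\|d^{vi}\|_1\le2r+O^*(t_v\log M+M^{-1/2}).
\end{equation}
Hence the force on $t_v$ is $MG_v(a)\pm O^*(\log M)$. The force on $a_v$ is $M^2(\sum_i\|d^{vi}\|_2^2-3r)\pm O^*(M)$.

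If $G_v(a)<-\gamma$, then $t_v\le M^{-3}$. By \eqref{eq:dsum}, the force on $a_v$ is below $-1$, so $a_v\le M^{-3}$.

If $G_v(a)>\gamma$, then $t_v\ge1/2$. At least $Q$ indices $i$ have $|\theta_{vi}|\le1$. For each of them choose $u,w$ with $G_u(x)(w-x_u)>\gamma$. The hypothesis for $y_u$ gives
\[
\gamma/2<tG_u(w-y_u)+tG_ud_u\le M^{-3}+3|d_u|,
\]
so $|d_u|\ge\gamma/7$. Thus $\sum_i\|d^{vi}\|_2^2\ge4r$, and $a_v\ge1-M^{-3}$.

In both cases, and trivially when $|G_v(a)|\le\gamma$, coordinate $v$ meets the condition of Theorem~\ref{th:ppad}.
\end{proof}

\paragraph{The amplifier.}
Let $\chi(z,b)$ be a CNF of polynomial size. Each clause has at most three literals, on distinct variables, and one clause is the single literal $z_1$. Extend literals to $[0,1]$ by $\neg\nu=1-\nu$, and set
\[
\viol(z,b)=\sum_iz_i(1-z_i)+\sum_{\text{clauses}}\ \prod_{\text{literals }\lambda}(1-\lambda),\qquad
\dist(z,c)=\sum_i\big(z_i(1-c_i)+c_i(1-z_i)\big).
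\]
An {\em amplifier} for $\chi$ reads an {\em input} $c$ and a {\em side input} $b$, and owns an {\em output} $o$. These vectors have entries in $[0,1]$, and $c,o$ have the length of $z$. The amplifier also owns variables $y,t,a$ as in $\Psi$. For each of the $O^*(M^2)$ coordinates $x_\ell$ of $x$, it owns a latch, consisting of a vector $z^\ell$ with entries in $[0,1]$, scalars $s_\ell,f_\ell,\sigma_\ell\in[0,1]$, and $q_\ell\in[0,4]$. Substitute $x_\ell=q_\ell-1$ in $\Psi$. With $U(q)=\frac12M^{10}\big((q-2)_+^2+(1-q)_+^2\big)$, the amplifier's function is
\begin{align*}
\Psi&+\sum_\ell\Big[U(q_\ell)+M^{11}s_\ell q_\ell+M^{12}s_\ell\big(\tfrac12-\dist(z^\ell,c)\big)-\dist(z^\ell,c)-M^{24}q_\ell\viol(z^\ell,b)\Big]\\
&+\sum_\ell\Big[M^{22}f_\ell(q_\ell-3)+M^{19}\sigma_\ell\Big(f_\ell-\sum_{\ell'<\ell}f_{\ell'}-\tfrac12\Big)\Big]
+M^{18}\sum_io_i\Big(\sum_\ell\sigma_\ell z^\ell_i-\tfrac12\Big).
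\end{align*}
Here $q_\ell$ locks a satisfying assignment into $z^\ell$, and $s_\ell$ records whether it equals the input. The flag $f_\ell$ records that the latch has closed, and $\sigma_\ell$ selects the first closed latch. The amplifier exerts a force of magnitude at most $M^{15}$ on each coordinate of $c$, and at most $M^{27}$ on each coordinate of $b$.

Let $\zeta=M^{-100}$. A vector is {\em clean} if every entry is within $\zeta$ of $0$ or $1$. A star denotes rounding to the nearest Boolean vector.

\begin{lemma}\label{lem:amp}
Let $b$ be clean, and add an arbitrary external force of magnitude at most $M^{17}$ to each $o_i$. Suppose that every variable $\nu$ owned by the amplifier satisfies $(\text{force on }\nu)\cdot(w-\nu)\le M^{-101}$ for all $w$ in its range. Then:
\begin{enumerate}
\item The output is clean, and either $o^*=0$ or $\chi(o^*,b^*)$ holds.
\item If $c$ is clean, $\chi(c^*,b^*)$ holds, and $o^*=0$, then the amplifier's variables yield a solution of $G$.
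\end{enumerate}
\end{lemma}
\begin{proof}
A force of magnitude at least $1/M$ puts a variable within $\zeta$ of the corresponding end of its range. Consider one latch and omit its index. The force on $q$ is
\begin{equation}\label{eq:q}
U'(q)+M^{11}s+M^{22}f-M^{24}\viol(z,b)+\partial_{x_\ell}\Psi,\qquad\text{where }|\partial_{x_\ell}\Psi|=O^*(M^2).
\end{equation}

Suppose $q>\zeta$. Then \eqref{eq:q} exceeds $-1/M$, so $\viol\le2M^{-2}$. Hence every $z_i$ is within $4M^{-2}$ of $z_i^*$, and $\chi(z^*,b^*)$ holds. The function $-\viol$ then pushes each $z_i$ toward $z_i^*$ with force at least $1/2$. Indeed, $-z_i(1-z_i)$ contributes nearly $1$, and a clause pushing the other way contains another literal that is nearly true, so it contributes $O(M^{-2})$.

If $q\ge1/2$, this push, multiplied by $M^{24}q$, dominates the other forces on $z$, which are $O(M^{18})$. So $z$ is clean and $\viol=O^*(\zeta)$. If $q\ge5/2$, then \eqref{eq:q} exceeds $1$, and $q\ge4-\zeta$.

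The force on $f$ is $M^{22}(q-3)\pm O^*(M^{21})$. Thus either $q<5/2$ and $f\le\zeta$, or $f\ge1-\zeta$ and $z$ is clean and satisfying. The output term exerts force $O^*(M^{18})$ on each $\sigma_\ell$. Therefore $\sigma$ is clean and indicates the first latch with $f^*=1$, if there is one. Finally, the output term pushes each $o_i$ toward the corresponding bit of that latch, or toward $0$ if there is none, with force at least $M^{18}/3$. This proves the first claim.

For the second claim, note that satisfying assignments are nonzero. So every latch has $q<5/2$ and $f,\sigma\le\zeta$. Suppose that $q\le\zeta$, or that $q>\zeta$ and $z^*=c^*$. The $\dist$ terms push $z$ toward $c^*$ with force at least $1-2\zeta$, and every opposing force is $O^*(M^{24}\zeta)$. Hence $z$ is clean, $z^*=c^*$, and both $\dist$ and $\viol$ are $O^*(\zeta)$. But then $s\ge1-\zeta$ and \eqref{eq:q} exceeds $1$, contradicting $q<5/2$.

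Consequently $q>\zeta$ and $z^*\ne c^*$. Then $\dist\ge0.9$ and $s\le\zeta$. If $q<1/2$, the force \eqref{eq:q} would be below $-1$, which is impossible. So $q\in[1/2,5/2]$, the vector $z$ is clean, and
\[
|U'(q_\ell)+\partial_{x_\ell}\Psi|\le M^{-70}\qquad\text{for every }\ell.
\]
It follows that $x_\ell$ is within $O^*(M^{-8})$ of its projection $\bar x_\ell$ onto $[0,1]$. For $w\in[0,1]$ we have $U'(q_\ell)(w-\bar x_\ell)\le0$, and so $\partial_{x_\ell}\Psi\cdot(w-\bar x_\ell)\ge-M^{-70}$. Replacing $x$ by $\bar x$ changes each partial derivative of $\Psi$ by $O^*(M^{-4})$. Lemma~\ref{lem:minmax} now applies to $(\bar x,y,t,a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:robust}]
For $j\in[d]$, let $\chi_j(z,b_1,\dots,b_{j-1})$ state that $z$ consists of a leading $1$, a string $v$, and the gate values of a circuit that verifies
\[
V(v)\ge(b_1\cdots b_{j-1}10\cdots0)_2.
\]
Build a chain of amplifiers for $\chi_j$, each taking the previous output as its input. Let $o^j$ be the last output of chain $j$, and let $b_j$ be its first coordinate. All amplifiers in chain $j$ have side input $(b_1,\dots,b_{j-1})$.

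The first input $c^j$ of each chain is computed from $o^1,\dots,o^d$ by a Boolean circuit. The circuit finds the string $v$ in the last nonzero $o^j$, taking $v=0^m$ if there is none. It then writes into each $c^j$ a leading $1$, the string $S(v)$, and the corresponding gate values. Implement this circuit with $\Gamma$ NOR gates, in topological order. Gate number $i$, with variable $\nu$ and inputs $\nu',\nu''$, contributes $\nu(\frac12-\nu'-\nu'')$ times the {\em scale} $M^{16+\Gamma-i}$. The amplifiers of chain $j$ contribute their functions times the scales $M^0,M^1,\dots,M^{\Gamma+20(d-j)}$, which fixes the length of the chain. Let $\Phi$ be the sum of all contributions.

Give each variable the weight $M^{30}$ times the scale of its owner. Rescale the variables $q_\ell$ to $[0,1]$ and expand all polynomials into monomials. Add dummy variables and terms so that both number $n$, for a sufficiently large polynomial $n\ge M^{131}$. The bounds in the statement then hold.

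Consider a stationary point. After division by the scale of its owner, each variable has the tolerance required in Lemma~\ref{lem:amp}. The external force on an intermediate output is at most $M\cdot M^{15}$ in these units. The external force on $o^j$ is $O^*(M^{15})$ from the gates and $O^*(M^7)$ from later chains. By induction on $j$, every output in chain $j$ is clean, and is zero or satisfies $\chi_j$. By induction on the gates, each gate is clean and correct, since the other terms containing it exert only an $O^*(1/M)$ fraction of its scale.

Now read everything after rounding. The selected string satisfies $V(v)\ge(b_1\cdots b_d)_2$. If $v$ does not solve $(S,V)$, then $V(S(v))\ge(b_1\cdots b_d)_2+1$. In that case some $b_j$ is zero, and for the last such $j$ the input $c^j$ satisfies $\chi_j$. Since $o^j=0$, some amplifier of chain $j$ has a satisfying input and a zero output. That amplifier yields a solution of $G$.
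\end{proof}

\subsection{A game whose equilibria have high entropy}

Fix an instance of Theorem~\ref{th:robust}, with $n$ large, and let $k\le n$. From now on, $O^*(\cdot)$ hides a factor $n^c$ for an absolute constant $c$ that does not depend on $P$. We take $P$ to be a sufficiently large fixed power of $n$. Set
\[
I=n^2,\quad T=2nI,\quad \rho=\frac1{12n^2},\quad h=\frac{\rho}{40nT},\quad R=P^{9k},\quad\Lambda=2^{n^4},\quad\eps=\Lambda^{-2kI-2}.
\]
The {\em speeds} are $\beta_j=P^{-3(k-j)-1}$ and $\alpha_j=\beta_j/P$, for $j\in[k]$. The {\em radii} are the numbers $\rho/2+(2l-1)h$ for $l\in[10nT]$. The open intervals of half-width $h$ around the radii are disjoint and lie in $(\rho/2,\rho)$. Let $H_a$ be the function with $H_a(0)=0$ whose derivative at $d$ is $d/a$ clipped to $[-1,1]$.

\paragraph{Strategies.}
A {\em block} is a pair $B=(j,\pi)$. Here $j\in[k]$, and $\pi$ is a sequence of fewer than $k$ triples $(t,r,\sigma)$, where $t\in[T]$, $r$ is a radius, and $\sigma\in\{0,1\}$. The length $|\pi|$ is the block's {\em depth}. For each $i\in[I]$, the block has two vectors of variables,
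\[
X_{B,i}\in[0,1]^n\qquad\text{and}\qquad Y_{B,i}\in[-1,2]^n.
\]
The first is a candidate stationary point. The second will track a coordinatewise median of the first, at a lower speed. A {\em strategy} $\xi$ assigns to every variable of every block a multiple of $1/R$ in its range.

Each pair $(i,u)$ gives two {\em tests}, with values $X_{B,i,u}-Y_{B,i,u}$ and $Y_{B,i,u}-X_{B,i,u}$. Order the $T$ tests by $(i,u)$ lexicographically. Let $D_{B,t}(\xi)$ be the maximum of $0$ and the values of the first $t$ tests, and put
\[
S_{B,i}(\xi)=\ind{D_{B,2n(i-1)}(\xi)\le\rho}\qquad(1\le i\le I+1).
\]
Thus $S_{B,i}=1$ when all candidates before the $i$th are close to their medians. We also define whether a sequence $\pi$ is {\em open} for $\xi$. Let $O_{(j,\emptyset)}=1$, and let
\[
O_{(j,\,\pi\circ(t,r,\sigma))}(\xi)=O_{(j,\pi)}(\xi)\cdot\ind{\ind{D_{(j,\pi),t}(\xi)\le r}=\sigma}.
\]
Using a fresh copy of a game for each observed history is an idea from the lower bounds of \citet{FGK23} and \citet{PR24b} for sparse equilibria.

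\paragraph{Payoffs.}
The players are a {\em hub}, numbered $0$, and $nk$ {\em checkers} $p=(e,\ell)$ with $e\in[n]$ and $0\le\ell<k$. All have the strategy set above, and superscripts indicate the player. Let $\phi^p_B=\phi_e$ if $B$ has depth $\ell$, and $\phi^p_B=0$ otherwise, so that $\sum_{p\ne0}\phi^p_B=\Phi$. For $B=(j,\pi)$ and $i\in[I]$, omitting the subscripts $B,i$ on variables, define
\begin{align*}
F^X_{B,i}&=O_B(\xi^0)\,S_{B,i}(\xi^0)\sum_{p\ne0}\Big[\phi^p_B(X^p)-\sum_u\frac{W_u}{\beta_j}H_{\beta_j}(X^p_u-X^0_u)\Big],\\
F^Y_{B,i}&=-O_B(\xi^0)\sum_u\Big[H_{\rho/2}(Y^0_u-X^0_u)+\sum_{p\ne0}\frac1{\alpha_j}H_{\alpha_j}(Y^p_u-Y^0_u)\Big].
\end{align*}
Every player has the utility
\[
F=\sum_{B=(j,\pi)}\ \sum_{i\in[I]}\Lambda^{-2(|\pi|I+i)}\big(F^X_{B,i}+\Lambda^{-1}F^Y_{B,i}\big).
\]

\begin{proposition}\label{prop:entropy}
Let $\mu$ be an $\eps$-CE of this game. If no profile in its support has a vector $X^0_{B,i}$ that is a stationary point, then $\mu$ has entropy at least $0.3k^2$ bits.
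\end{proposition}

\paragraph{Analysis.}
Fix such a $\mu$, displaying no stationary point. We write $\E[f;A]$ for $\E[f\mathbf 1_A]$, and put $\eta=2^{-n^3}$. Each variable $v$ of a block $B=(j,\pi)$ has a speed $a$, a {\em drift} $f_v$, and an event on which it is {\em active}:
\begin{center}
\begin{tabular}{@{}llll@{}}
$v$ & $a$ & $f_v$ & active when\\
\midrule
$X_{B,i,u}$ & $\beta_j$ & $\sum_{p\ne0}\partial_u\phi^p_B(X^p)/W_u$ & $O_B(\xi^0)=S_{B,i}(\xi^0)=1$\\
$Y_{B,i,u}$ & $\alpha_j$ & $H'_{\rho/2}(X^0_u-Y^0_u)$ & $O_B(\xi^0)=1$
\end{tabular}
\end{center}
The first lemma says that the players nearly agree on active variables. It also says that the drift cannot point consistently toward an endpoint on an event that all players recognize.

\begin{lemma}\label{lem:dev}
Let $Z$ map each strategy to an endpoint of the range of $v$ or to $\bot$. Let $A$ be the event that $v$ is active and $Z(\xi^0)\ne\bot$. Let $m$ be the probability that $v$ is active and the values $Z(\xi^p)$ are not all equal. Then
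\begin{align}
\E\Big[\sum_p|v^p-v^0|;A\Big]&\le O^*(a\Pr[A]+m+\eta),\label{eq:noise}\\
\E\big[f_v\cdot(Z(\xi^0)-v^0);A\big]&\le O^*(a\Pr[A]+m/a+\eta).\label{eq:drift}
\end{align}
\end{lemma}
\begin{proof}
Consider the following deviation of player $p$. If $Z(\xi^p)\ne\bot$, it moves $v^p$ by $1/R$ toward $Z(\xi^p)$ with probability $|Z(\xi^p)-v^p|/3$.

Let $K=F^X_{B,i}/W_u$ or $K=F^Y_{B,i}$, according to the type of $v$. The deviation does not change whether $v$ is active. Every other term of $F$ that involves $v$ has a coefficient smaller by a factor of at least $\Lambda$, and $\eps$ is also smaller than the coefficient of $K$ by that factor. The number of terms, their magnitudes and $R$ are all at most $2^{O(n^2)}$. The derivative $\partial_{v^p}K$ is $O^*(a^{-2})$-Lipschitz in $v^p$, and $R\ge a^{-3}$. Add the equilibrium inequalities of all players, divide by the coefficient of $K$, and multiply by $3R$. This gives
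\[
\E\Big[\sum_{p:\,Z(\xi^p)\ne\bot}\partial_{v^p}K\cdot(Z(\xi^p)-v^p)\Big]\le O^*(a)(\Pr[A]+m)+\eta.
\]
Profiles where $v$ is inactive contribute nothing to the left side. Those where it is active and the values of $Z$ differ contribute $O^*(m/a)$ in absolute value. On the rest of $A$, writing $d_p=v^p-v^0$, the sum equals
\[
f_v\cdot(Z(\xi^0)-v^0)\ \pm\ O^*\Big(\sum_p|d_p|\Big)+\sum_p\frac{d_pH_a'(d_p)}a.
\]
The first two terms are $O^*(1)$, and $dH'_a(d)/a\ge|d|/a-1$. This proves \eqref{eq:noise}. Using $dH_a'(d)\ge0$ instead, and bounding the middle term by \eqref{eq:noise}, proves \eqref{eq:drift}.
\end{proof}

A {\em labeling} is a function $\kappa$ on strategies. A label $\lambda$ and a pair $B=(j,\pi)$ define the {\em cell}
\[
\mathcal C=\{\kappa(\xi^0)=\lambda,\ O_B(\xi^0)=1\}.
\]
We call this cell {\em good} if
\begin{equation}\label{eq:good}
\Pr\big[O_B(\xi^0)=1,\text{ and some but not all players have label }\lambda\big]+\eta\le\frac{\alpha_j}P\Pr[\mathcal C].
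\end{equation}
Let $\Delta_B$ be the sum of $|v^p-v^0|$ over all players $p$ and all active variables $v$ of $B$. The next lemma splits a good cell into two substantial parts with little mass near their boundary.

\begin{lemma}\label{lem:split}
Let $\mathcal C$ be a good cell of a block $B=(j,\pi)$. Then $\E[\Delta_B\mid\mathcal C]=O^*(\beta_j)$. Moreover, there are $t\in[T]$ and a radius $r$ such that
\[
0.2\le\Pr[D_{B,t}(\xi^0)\le r\mid\mathcal C]\le0.9\qquad\text{and}\qquad\Pr\big[|D_{B,t}(\xi^0)-r|<h\mid\mathcal C\big]\le\frac1{10n}.
\]
\end{lemma}
\begin{proof}
We omit $B$, and evaluate $D_t$ and $S_i$ at $\xi^0$. Apply Lemma~\ref{lem:dev} with $Z$ equal to a fixed endpoint on strategies with label $\lambda$, and $\bot$ elsewhere. Then $A\subseteq\mathcal C$, and \eqref{eq:good} bounds $m+\eta$. Summing \eqref{eq:noise} over the variables gives the bound on $\Delta_B$. For a variable $Y_{i,u}$ it gives the stronger bound
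\begin{equation}\label{eq:ynoise}
\E\Big[\sum_p|Y^p_{i,u}-Y^0_{i,u}|\Bigm|\mathcal C\Big]=O^*(\alpha_j).
\end{equation}

Next, use \eqref{eq:drift} for $v=Y_{i,u}$ and the endpoint $2$. It gives $\E[f_v\cdot(2-v^0)\mid\mathcal C]\le O^*(1/P)$. The integrand is always at least $-2$, since it is negative only when $v^0>X^0_{i,u}\ge0$. It is at least $1$ when $X^0_{i,u}-v^0>\rho/2$. So this last event has conditional probability at most $0.7$. The endpoint $-1$ treats the opposite test in the same way. Hence each test exceeds $\rho/2$ with conditional probability at most $0.7$.

By averaging over the $10nT$ radii, choose $r$ with $\sum_t\Pr[|D_t-r|<h\mid\mathcal C]\le1/(10n)$. If $\Pr[D_t\le r\mid\mathcal C]<0.9$ for some $t$, take the first such $t$. That probability is at least $0.9-0.7$, and we are done.

It remains to rule out $\Pr[S_{I+1}=1\mid\mathcal C]\ge0.9$. In that case some $i\in[I]$ has
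\begin{equation}\label{eq:plateau}
\Pr[S_i=1,\ S_{i+1}=0\mid\mathcal C]\le0.1/I.
\end{equation}
Partition $\mathbb R^n$ into boxes of side $\rho$, using a randomly shifted grid. By \eqref{eq:ynoise}, we can fix the shift so that, given $\mathcal C$, the vectors $Y^p_i$ of all players lie in one box except with probability $O^*(\alpha_j)$.

Consider the support profiles in $\mathcal C\cap\{S_{i+1}=1\}$ for which $Y^0_i$ lies in a given box, if there are any. Their vectors $X^0_i$ are within $3\rho$ of one another, and none is stationary. Each function $g_u(x)(w-x_u)$ is $2n$-Lipschitz. We can therefore assign to the box one pair $(u,w)$ such that all these profiles satisfy
\begin{equation}\label{eq:violation}
g_u(X^0_i)(w-X^0_{i,u})\ge\frac1n-6n\rho=\frac1{2n}.
\end{equation}
Define $Z_u(\xi)=w$ if $\kappa(\xi)=\lambda$ and the box of $Y_i(\xi)$ is assigned $(u,w)$. Otherwise let $Z_u(\xi)=\bot$. Apply \eqref{eq:drift} to $v=X_{i,u}$ and $Z_u$. Here $m=O^*(\alpha_j)\Pr[\mathcal C]$, and $f_v=g_u(X^0_i)\pm O^*(\Delta_B)$ on the corresponding event $A_u$. Thus
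\[
\sum_u\E\big[g_u(X^0_i)(Z_u(\xi^0)-X^0_{i,u});A_u\big]\le O^*(\beta_j+\alpha_j/\beta_j)\Pr[\mathcal C]=O^*(1/P)\Pr[\mathcal C].
\]
The events $A_u$ are disjoint, lie in $\mathcal C\cap\{S_i=1\}$, and cover $\mathcal C\cap\{S_{i+1}=1\}$. Since $|g_u|\le n$, inequalities \eqref{eq:plateau} and \eqref{eq:violation} bound the left side from below by
\[
\Big(\frac{0.9}{2n}-\frac{0.1n}I\Big)\Pr[\mathcal C]=\frac{0.35}n\Pr[\mathcal C].
\]
A good cell has positive probability, so this contradicts the choice of $P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
We construct labelings $\kappa_1,\dots,\kappa_{k+1}$, starting with a constant $\kappa_1$. Let $e_j$ be the probability that the players do not all have the same label under $\kappa_j$. Each step multiplies the number of labels by at most $2^k+1$, and ensures
\begin{equation}\label{eq:induction}
e_{j+1}\le e_j+O^*(\beta_j)\qquad\text{and}\qquad\Ent(\kappa_{j+1}(\xi^0))\ge\Ent(\kappa_j(\xi^0))+0.3k,
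\end{equation}
where $\Ent$ is entropy and the hidden factor does not depend on $j$. The proposition follows.

For each label $\lambda$ of $\kappa_j$, grow a binary tree of cells from the block $(j,\emptyset)$. Split each good cell of depth less than $k$ using the pair $(t,r)$ from Lemma~\ref{lem:split}. Its two parts are the cells obtained by appending $(t,r,0)$ and $(t,r,1)$ to $\pi$. All other cells are leaves. At each split, also choose a margin $\theta\in(0,h)$ as specified below.

A strategy $\xi$ follows a path down the tree of $\lambda=\kappa_j(\xi)$. If $|D_{B,t}(\xi)-r|\le\theta$ at some split on this path, put $\kappa_{j+1}(\xi)=(\lambda,\bot)$. Otherwise, its new label consists of $\lambda$ and its leaf.

{\em Agreement.} Consider a profile in a cell $\mathcal C$ that is split. For every checker $p$,
\[
\big|\min\{D_{B,t}(\xi^p),\rho\}-\min\{D_{B,t}(\xi^0),\rho\}\big|\le\Delta_B.
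\]
This is clear if the first $t$ tests involve only active variables. Otherwise one of those tests exceeds $\rho$ for the hub. The first such test involves active variables, so both truncated values lie in $[\rho-\Delta_B,\rho]$.

Classify $D_{B,t}$ as below $r-\theta$, above $r+\theta$, or in between. For uniformly random $\theta$, some checker is classified differently from the hub with probability $O^*(\Delta_B)$. Fix $\theta$ so that this has probability $O^*(\beta_j)$ given $\mathcal C$. Players who share a label under $\kappa_j$, and who are classified alike at every split on the hub's path, share a label under $\kappa_{j+1}$. The split cells have total probability at most $k$. This proves the first part of \eqref{eq:induction}.

{\em Entropy.} We now know that $e_1=0$ and $e_j=O^*(\beta_{j-1})=O^*(\alpha_j/P^2)$ for $j>1$. The leaves of one tree have disjoint events $\{O_B(\xi^0)=1\}$, and there are at most $2^{3n^2}$ leaves overall. Summing the negation of \eqref{eq:good}, the leaves of depth less than $k$ have total probability at most
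\[
\frac P{\alpha_j}\big((nk+1)e_j+2^{3n^2}\eta\big)\le0.1.
\]
So the hub meets at least $0.9k$ splits in expectation. Each split has conditional entropy at least $0.46$. By the chain rule, the hub's leaf has entropy at least $0.4k$ given $\kappa_j(\xi^0)$. The hub receives a label $(\lambda,\bot)$ with probability at most $k/(10n)\le0.1$, and that label hides at most $k$ bits of the leaf. This proves the second part of \eqref{eq:induction}.
\end{proof}

\subsection{Trees and networks}

Call a triple $(B,i,u)$ a {\em position}.

\begin{lemma}\label{lem:tree}
In time $n^{O(k\log n)}$, one can order the positions and represent each player's strategies by a tree-form decision problem with the following properties.
\begin{enumerate}
\item Each terminal node carries a position. The positions below any node form an interval, and the root has all of them. The children of a decision point have the same interval. The intervals of the children of an observation point partition its interval. In particular, a strategy allows exactly one terminal node at each position.
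\item There is an explicit table $A$ such that $F$ is the sum, over all checkers $p$ and all positions, of $A(\tau^0,\tau^p)$. Here $\tau^0$ and $\tau^p$ are the terminal nodes allowed at that position by the hub and by $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with the hub. Round each $D_{B,t}$ up to the nearest element of the set consisting of the radii, $\rho$ and $\infty$. Read the $nI$ pairs $(X_{B,i,u},Y_{B,i,u})$ of a block in order. Between two pairs, keep a {\em state} consisting of the current rounded maximum and the bit $S_{B,i}$ for the next pair. There are polynomially many states in $n$. Each state is determined by the previous state and the pair just read.

The hub first observes $j$ and enters the block $(j,\emptyset)$. On entering a block, it chooses the final state. Given a range of pairs whose two end states are known, it chooses the state in the middle and observes which half to enter. When one pair remains, it chooses the rounded maximum after the first of that pair's two tests. It then observes one of two kinds of instruction. On ``stop'', it chooses the exact values of the pair and reaches a terminal node. Otherwise it is told to enter a child block whose last triple $(t,r,\sigma)$ uses one of these two tests. Throughout, we offer only choices that are consistent with the earlier ones and can be completed.

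Tree-form strategies correspond bijectively to strategies $\xi$. The observations have the same structure whatever the decisions are, so depth-first order gives the order on positions. A path passes through at most $k$ blocks. In each block it meets $O(\log n)$ nodes with polynomially many children, and only its last decision has $O(R^2)$ options. The size is therefore $n^{O(k\log n)}$. The terminal node at $(B,i,u)$ determines $O_B$, $S_{B,i}$ and the pair of values.

Now consider a checker $(e,\ell)$. For each $(B,i)$ with $B$ of depth $\ell$, take the smallest interval that contains the positions $(B,i,\cdot)$. These intervals are disjoint. The checker observes one of them, or a single position outside all of them. In an interval, it chooses the at most four coordinates of $X_{B,i}$ on which $\phi_e$ depends, and then observes a position. Finally, it chooses the values at its position that are not yet fixed. This tree has size $n^{O(k)}$. Its terminal node at $(B,i,u)$ determines the pair of values and $\phi^p_B(X^p_{B,i})$.

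Assign each $\phi^p_B$ term of $F$ to the position with $u=1$. Assign each term that involves only the hub to the first checker. Every term then has the required form.
\end{proof}

\paragraph{The extensive-form game.}
Merge all checkers into one player, who first observes $p$ and then faces the tree of checker $p$. By Lemma~\ref{lem:tree}, $F$ is bilinear in the tree-form strategies of this player and the hub. Any deviation of one checker is available to the merged player. So an $\eps$-CE of this two-player game is an $\eps$-CE of the original game. If it has at most $2^{k^2/4}$ profiles, Proposition~\ref{prop:entropy} shows that one of them displays a stationary point. We find that point by inspection, and Theorem~\ref{th:robust} turns it into a solution. This proves Theorem~\ref{th:main} for extensive-form games.

\paragraph{The network.}
As in \citet{ARV08}, we let routes cross in shared arcs and use large private costs to prevent turns at the crossings. Scale $A$ by a positive integer to make it integral, and put $c(\tau,\tau')=\max A-A(\tau,\tau')\ge0$. Let $L$ be the number of positions, and let $m=nk$ be the number of checkers.

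Turn each tree into a series-parallel network. A terminal node becomes an arc, a decision point becomes a parallel composition, and an observation point becomes a series composition. The hub traverses the positions in increasing order, and every checker traverses them in decreasing order. Routes correspond bijectively to strategies.

For each hub terminal $\tau$ and each checker terminal $\tau'$ at the same position, create a {\em shared arc} of slope $c(\tau,\tau')$ on two new nodes. Let $Q$ exceed the number of shared arcs. Give the shared arcs of position $l$ distinct integer {\em heights} strictly between $(l-1)Q$ and $lQ$. Both endpoints of a shared arc have its height. Nodes of the series-parallel networks that lie between positions $l$ and $l+1$ have height $lQ$, for $0\le l\le L$.

Replace the arc of each terminal node by a {\em track}, which is a path through all shared arcs of that terminal, connected by {\em private arcs}. Hub tracks visit their shared arcs in increasing height, and checker tracks in decreasing height. Thus every private arc of the hub ascends, and every private arc of a checker descends. Choose nonnegative integer slopes on the private arcs so that every track has the same total slope $\omega$. Finally, put $K=1+(m+1)L\omega$, and add to the slope of each private hub arc $K$ times its ascent.

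Call a route {\em proper} if it follows its owner's tracks. On a proper profile, a shared arc has two users exactly when both of its terminal nodes are allowed. So checker $p$ pays a constant plus $\sum c(\tau^0,\tau^p)$, summed over positions. The hub pays a constant plus the total of these sums over all checkers. A switch between proper routes therefore changes the deviator's utility by exactly the change in the scaled $F$.

\begin{lemma}\label{lem:network}
Let $C_{\max}\ge1$ bound every player's cost in every profile, and let $\eps'=\eps/(8mC_{\max}^2)$. Any $\eps'$-CE of the network game, conditioned on all routes being proper, is an $\eps$-CE of the game with utility $F$.
\end{lemma}
\begin{proof}
An improper route of a checker uses a private hub arc, so it costs at least $K$. A proper route costs at most $(m+1)L\omega=K-1$, whatever the others do. Consider the deviation that replaces every improper route by a fixed proper one. It shows that each checker is improper with probability at most $\eps'$.

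An improper route of the hub uses a private arc of a checker. It must make up for that descent, so it ascends at least $LQ+1$ and costs at least $KLQ+K$. If all checkers are proper, a proper hub route costs at most $KLQ+2L\omega\le KLQ+K-1$. The same deviation now shows that the hub is the only improper player with probability at most $\eps'+mC_{\max}\eps'$.

So the profile is improper with probability $q\le3mC_{\max}\eps'\le1/2$. Extend any deviation on proper routes by the identity on improper ones. Its expected gain after conditioning is at most $(\eps'+qC_{\max})/(1-q)\le\eps$. Undoing the scaling preserves this bound.
\end{proof}

The network and $\eps'$ can be computed in time $n^{O(k\log n)}$. Conditioning does not enlarge the support. Lemma~\ref{lem:network}, Proposition~\ref{prop:entropy} and Theorem~\ref{th:robust} thus complete the proof of Theorem~\ref{th:main}. \qed

\section{Conclusion and Future Research}

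In network congestion games and in common-payoff extensive-form games, correlated equilibria capture the whole of $\CLS$, up to quasi-polynomial reductions. The advantage that correlation has over Nash equilibrium in explicit congestion games disappears once strategies are routes. Three questions remain.

\begin{enumerate}
\item Can the reduction be made polynomial? Each additional speed and each additional level of nesting multiplies the size of our game by at least a polynomial in $n$. Each pair of them contributes only constant entropy.
\item Is it $\CLS$-hard to {\em sample} from a correlated equilibrium? Proposition~\ref{prop:entropy} says nothing about equilibria of high entropy, which an efficient sampler might produce.
\item Does the theorem hold in acyclic networks, or in networks with a constant number of players? Our construction uses many checkers and sends them against the direction of the hub.
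\end{enumerate}

\end{document}
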